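\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[subsection]{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Tr}{\operatorname{Tr}_\Gamma}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rtop}{\rho_{\mathrm{top}}}
\newcommand{\ran}{\rho_{\mathrm{an}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}

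\begin{document}
\title{The $L^2$-torsion of non-uniform lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the combinatorial $L^2$-torsion of every $L^2$-acyclic lattice in a semisimple Lie group equals its covolume times the analytic $L^2$-torsion of the symmetric space. For non-uniform lattices this was known for real hyperbolic spaces and for groups of even deficiency. In particular, $SL_3(\ZZ)$ and $SL_4(\ZZ)$ have non-zero $L^2$-torsion. We also show that the Novikov--Shubin invariants of all lattices in semisimple Lie groups are positive. Both results follow from an $L^2$ Cheeger--M\"uller theorem for manifolds of finite volume. Its proof adapts Braverman's method of comparing determinants through traces of resolvents.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The $L^2$-torsion of a lattice}
Let $G$ be a connected linear semisimple Lie group without compact factors and let $K$ be a maximal compact subgroup. Give $X=G/K$ the Killing metric, and set $n=\dim X$. The number $\delta(G)=\rk_\CC G-\rk_\CC K$ is the \emph{deficiency} of $G$. Let $V$ be a finite dimensional complex representation of $G$. When $\delta(G)>0$, the heat kernel of $X$ defines a number $t(X,V)$, the analytic $L^2$-torsion per unit volume, cf.\ Subsection~\ref{SS:symm}.

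A torsion-free lattice $\Gamma\subset G$ has a finite classifying space. Its $L^2$-cochain complex with coefficients in $V$ defines spectral counting functions $N_p(\lambda)$. If this complex is det-acyclic (Definition~\ref{D:acyclic}), it also defines the combinatorial $L^2$-torsion $\rtop(\Gamma,V)$.

\begin{Thm}\label{T:lattice}
Let $\Gamma\subset G$ be a torsion-free lattice, uniform or not.

1. There is $a>0$ such that $N_p(\lambda)-N_p(0)=O(\lambda^a)$ as $\lambda\to0$, for all $p$. That is, all Novikov--Shubin invariants of $(\Gamma,V)$ are positive.

2. If $\delta(G)>0$, then the $L^2$-cochain complex is det-acyclic and
\[
 \rtop(\Gamma,V)\ =\ t(X,V)\,\vol(\Gamma\backslash X).
\]
\end{Thm}

For trivial $V$ the condition $\delta(G)>0$ is equivalent to the $L^2$-acyclicity of $\Gamma$, cf.\ \cite{CG,Ol}. Olbrich \cite{Ol} computed $t(X,\CC)$ for all $X$. It is non-zero exactly when $\delta(G)=1$, and then its sign is $(-1)^{(n-1)/2}$. For a lattice with torsion, define $\rtop$ by passing to a torsion-free subgroup of finite index and dividing by the index.

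\begin{Cor}
Suppose $\delta(G)>0$. A lattice in $G$ has non-zero $L^2$-torsion if and only if $\delta(G)=1$. In particular, $\rtop(SL_m(\ZZ),\CC)$ is positive for $m=3,4$ and is zero for all $m\ge5$.
\end{Cor}

For uniform lattices, part~2 of Theorem~\ref{T:lattice} is a case of the $L^2$ Cheeger--M\"uller theorem of Burghelea, Friedlander, Kappeler and McDonald \cite{BFKM} and of its twisted version \cite{Zh}. L\"uck and Schick \cite{LS} proved it for real hyperbolic manifolds of finite volume, and Wa{\ss}ermann \cite{Wa} extended their result to non-trivial $V$. Kammeyer \cite{Ka} showed that $\rtop(\Gamma,\CC)=0$ when $\delta(G)$ is positive and even. To our knowledge the case of odd deficiency, which contains all the non-zero values, has remained open for irreducible non-uniform lattices of higher rank.

The equality for trivial $V$ is predicted by the conjecture of L\"uck, Sauer and Wegner \cite{LSW} that $L^2$-torsion is proportional under measure equivalence. Theorem~\ref{T:lattice} confirms this conjecture for any two lattices in $G$, coupled through $G$. It also gives a combinatorial meaning to the limit of the regularized analytic torsions of congruence quotients, studied by Matz and M\"uller \cite{MM} and by Berland \cite{Be}.

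Positivity of the Novikov--Shubin invariants was conjectured for all compact manifolds by Lott and L\"uck \cite{LL}, and fails in general by Grabowski \cite{Gr}. For uniform lattices it follows from \cite{Ol}. For lattices of $\QQ$-rank one, \cite{Ka} gives upper bounds. We have not found positivity in the literature for general non-uniform lattices.

\subsection{Manifolds with thin ends}
Let $M$ be a complete Riemannian manifold of dimension $n$ with a Galois $\Gamma$-covering $\widetilde M$. Let $F$ be a flat bundle over $M$ with a Hermitian metric which induces a flat metric on $\det F$. Assume that $(\widetilde M,F)$ has bounded geometry, cf.\ Subsection~\ref{SS:bg}.

\begin{Def}\label{D:tame}
A smooth proper function $h:M\to\RR$, bounded below, is called \emph{tame} if
\begin{itemize}
\item[(a)] $\nabla^jh$ is bounded for every $j\ge1$;
\item[(b)] $|\nabla h|\ge c>0$ outside a compact set;
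\item[(c)] $\vol\{h\ge T\}\le Ce^{-\beta T}$ for some $C,\beta>0$ and all $T$.
\end{itemize}
\end{Def}

If $h$ is tame, then $M$ has finite volume. For large $T$ the sets $\{h\le T\}$ are mutually diffeomorphic compact manifolds with boundary, and they are deformation retracts of $M$. We call any of them the \emph{core} $M_0$.

\begin{Thm}\label{T:main}
Suppose that $M$ carries a tame function.

1. Fix $p$. If the counting function of the Laplacian on $\widetilde M$ in degree $p$ is $O(\lambda^a)$ for some $a>0$, then the same holds, with another exponent, for the cellular Laplacian of $M_0$ in degree $p$.

2. If the $L^2$ de Rham complex of $(\widetilde M,F)$ is det-acyclic, then so is the cellular complex of $M_0$, and
\[
 \rtop(M_0)\ =\ \ran(M).
\]
\end{Thm}

\subsection{A sketch of the proof}
As in \cite{CG,LS}, we exhaust $M$ by compact pieces. Let $D_T$ be the double of $\{h\le T\}$. The analytic torsion of $D_T$ equals its combinatorial torsion, so it does not depend on $T$. The problem is to show that it tends to $2\ran(M)$. There is no spectral gap in general, and the small eigenvalues must be controlled uniformly in $T$.

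The key idea is taken from Braverman's proof of the Cheeger--M\"uller theorem \cite[\S5]{Br}. For $k>n/2$ he writes a determinant in the form
\begin{equation}\label{E:split0}
 k\log\det\Delta\ =\ L(\Delta)\ -\ \int_0^1\Tr(\Delta^k+\tau)^{-1}\,d\tau .
\end{equation}
All the regularization is in the term $L(\Delta)$, which is insensitive to small eigenvalues. The second term is an ordinary trace. For two operators which agree on an open set, it can be compared by means of the resolvent identity. In \cite{Br} the two operators are Witten Laplacians which agree near the critical points. Here they are the Laplacians of $D_T$ and of two copies of $M$, which agree outside a set of volume $O(e^{-\beta T})$.

The resolvent identity controls the integral in \eqref{E:split0} down to $\tau=\eps:=e^{-\beta T/4}$. The gradient flow of $h$ identifies $D_T$ with a fixed manifold, with distortion exponential in $T$. This controls the range $\tau\le e^{-\kappa T}\eps$, for some $\kappa>0$. The remaining range has logarithmic length only $\kappa T$, and monotonicity in $\tau$ shows that it is negligible. A similar balance between a small size and the logarithm of a large norm appears in the work of Abert, Bergeron, Fr\k{a}czyk and Gaboriau on torsion in homology \cite{ABFG}.

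\subsection{Results used without proof}
The argument relies on the following known facts. Each is stated where it is needed.
\begin{itemize}
\item The comparison of analytic and combinatorial $L^2$-invariants on closed manifolds, Theorem~\ref{T:closed}.
\item The invariance properties and the sum formula for $\rtop$, Subsection~\ref{SS:cell}.
\item Elliptic and heat kernel estimates in bounded geometry, Subsection~\ref{SS:bg}.
\item Arithmeticity, reduction theory and the structure of rank one cusps, Lemma~\ref{L:tame}.
\item The Plancherel theorem and the cohomology of the discrete series, Lemma~\ref{L:planch}.
\end{itemize}

\section{The combinatorial $L^2$-torsion}

\subsection{Counting functions}
Let $(H^\bullet,d)$ be a complex of Hilbert $\Gamma$-modules with closed, densely defined, equivariant differentials. Let $\Delta_p$ be its Laplacian in degree $p$ and let $\Tr$ be the von Neumann trace. Set
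\[
 N_p(\lambda)=\Tr\one_{[0,\lambda]}(\Delta_p),\qquad
 E_p(\lambda)=\Tr\one_{(0,\lambda]}(d_p^*d_p).
\]
These numbers are finite for all complexes considered below. The Hodge decomposition gives
\begin{equation}\label{E:hodge}
 N_p(\lambda)\ =\ N_p(0)+E_p(\lambda)+E_{p-1}(\lambda).
\end{equation}

\begin{Def}\label{D:acyclic}
The complex is \emph{det-acyclic} if $\int_0^1N_p(\lambda)\,d\lambda/\lambda<\infty$ for all $p$. Equivalently, it is $L^2$-acyclic and of determinant class.
\end{Def}

The next lemma is standard, cf.\ \cite{GS}. We recall the proof because we need the constant.

\begin{Lem}\label{L:dil}
Let $\Phi:H^\bullet\to H'^\bullet$ be an equivariant isomorphism of complexes with $\|\Phi^{\pm1}\|\le\Lambda$. Then $N_p(\lambda)\le N'_p(\Lambda^4\lambda)$ for all $\lambda\ge0$.
\end{Lem}
\begin{proof}
The number $N_p(0)$ is the dimension of the reduced cohomology, so it is preserved. By the variational principle, $E_p(\lambda)$ is the supremum of the $\Gamma$-dimensions of the closed invariant subspaces of $H^p/\ker d_p$ on which $\|du\|^2\le\lambda\|u\|^2$. The map induced by $\Phi$ on this quotient, and its inverse, have norm at most $\Lambda$. Hence $E_p(\lambda)\le E'_p(\Lambda^4\lambda)$, and \eqref{E:hodge} applies.
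\end{proof}

\subsection{The cellular complex}\label{SS:cell}
Let $W$ be a finite CW-complex with a $\Gamma$-covering $\widetilde W$, possibly disconnected. Let $F$ be a flat bundle over $W$ with a flat metric on $\det F$. At one point of each cell choose a metric on $F$ inducing the given metric on $\det F$. The square summable cochains on $\widetilde W$ with values in $F$ then form a Hilbert complex $C^\bullet(W)$. If it is det-acyclic, the \emph{combinatorial $L^2$-torsion} is
\[
 \rtop(W)\ =\ -\frac12\sum_p(-1)^p\,p\,\Tr\log\Delta_p .
\]

We use the following properties, cf.\ \cite[Ch.~2, 3]{Lu} and \cite{CFM}. Near $\lambda=0$, the functions $N_p$ are homotopy invariant up to dilation of $\lambda$. The number $\rtop$ is independent of the choices and is a simple homotopy invariant. Both $N_p$ and $\rtop$ are multiplied by the index when $\Gamma$ is replaced by a subgroup of finite index. If $W=W_1\cup W_2$ and the subcomplexes $W_1$, $W_2$, $W_1\cap W_2$ are det-acyclic, then
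\begin{equation}\label{E:sum}
 \rtop(W)=\rtop(W_1)+\rtop(W_2)-\rtop(W_1\cap W_2).
\end{equation}
The Whitehead group of a torsion-free lattice vanishes \cite{KLR}. So $\rtop(\Gamma,V)$ may be computed from any finite classifying space.

\begin{Lem}\label{L:double}
Let $W$ be a compact manifold with boundary $Z$ and let $D$ be its double. Pull the covering and the bundle back to $D$ by the folding map.

1. There is $C$ such that $N_p(W,\lambda)\le N_p(D,C\lambda)$.

2. If $D$ and $Z$ are det-acyclic, then so is $W$, and $2\rtop(W)=\rtop(D)+\rtop(Z)$.
\end{Lem}
\begin{proof}
Triangulate $D$ symmetrically. The folding map is then a cellular retraction onto $W$, so $C^\bullet(D)$ is isomorphic to $C^\bullet(W)\oplus C^\bullet(D,W)$. Lemma~\ref{L:dil} gives the first claim. The second follows from the first and \eqref{E:sum}.
\end{proof}

\section{The analytic $L^2$-torsion}

\subsection{Bounded geometry}\label{SS:bg}
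Let $Y$ be a complete Riemannian manifold of finite volume and of dimension $m\le n$. Let $\widetilde Y$ be a $\Gamma$-covering and let $(F,g^F)$ be a flat bundle with a Hermitian metric. We say that $(\widetilde Y,F)$ has \emph{bounded geometry} if the injectivity radius of $\widetilde Y$ is positive, and the curvature tensor and the form $(g^F)^{-1}\nabla^Fg^F$ are bounded together with all their covariant derivatives. No condition is placed on the injectivity radius of $Y$ itself.

Let $\Delta$ be the Laplacian on $F$-valued $p$-forms on $\widetilde Y$. Fix an integer $k>n/2$ for the rest of the paper. The constants in the following three estimates depend only on the bounds for the geometry, cf.\ \cite{CGT,Roe,Sh1}. First, the Sobolev norms satisfy
\begin{equation}\label{E:ell}
 \|u\|_{H^j}\ \le\ C\,\|(\Delta+1)^{j/2}u\|_{L^2},\qquad 0\le j\le2k .
\end{equation}
By the Sobolev embedding, $(\Delta^k+1)^{-1/2}$ therefore maps $L^2$ to bounded continuous forms. Let $\|\cdot\|_1$ and $\|\cdot\|_2$ be the trace norm and the Hilbert--Schmidt norm defined by $\Tr$. It follows that, for every Borel set $W\subset Y$,
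\begin{equation}\label{E:HS}
 \big\|(\Delta^k+1)^{-1/2}\one_W\big\|_2^2\ \le\ C\vol(W).
\end{equation}
Finally, for $0<t\le1$,
\begin{equation}\label{E:heat}
 \Tr e^{-t\Delta}=\sum_{0\le j\le m/2}a_j\,t^{j-m/2}+r(t),\qquad
 |r(t)|\le C\vol(Y)\,t^{1/2}.
\end{equation}
Each $a_j$ is the integral over $Y$ of a bounded function determined by the local geometry.

\subsection{The determinant}
Let $\gamma$ be Euler's constant, and put $a_{m/2}=0$ if $m$ is odd. Set
\begin{equation}\label{E:S}
 S(\Delta)\ =\ \int_0^1r(t)\,\frac{dt}t+\sum_{0\le j<m/2}\frac{a_j}{j-m/2}+\gamma\,a_{m/2}.
\end{equation}
This is the derivative at $0$ of the small time part of the zeta function of $\Delta$. If $\int_0^1N_p(\lambda)\,d\lambda/\lambda<\infty$, set
\[
 \log\det\Delta\ =\ -S(\Delta)-\int_1^\infty\Tr e^{-t\Delta}\,\frac{dt}t .
\]

\begin{Def}
If the $L^2$ de Rham complex of $(\widetilde Y,F)$ is det-acyclic, the \emph{analytic $L^2$-torsion} of Lott \cite{Lo} and Mathai \cite{Ma} is
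\[
 \ran(Y)\ =\ -\frac12\sum_p(-1)^p\,p\,\log\det\Delta_p .
\]
\end{Def}

\begin{Thm}\label{T:closed}
Suppose that $Y$ is closed and that $g^F$ induces a flat metric on $\det F$.

1. For small $\lambda$, the analytic and the cellular counting functions in degree $p$ bound each other after a dilation of $\lambda$.

2. If the two complexes are det-acyclic, then $\ran(Y)=\rtop(Y)$.
\end{Thm}

Part~1 is proved in \cite{Ef,GS}, and in \cite{Sh2} for general $F$. Part~2 is proved in \cite{BFKM} for unitary $F$. In general it follows from Zhang's formula \cite{Zh}, whose local term vanishes because the metric on $\det F$ is flat. For a disconnected covering, one applies these results to its components and their stabilizers.

\section{The deformation of the double}

\subsection{A normalization}
Let $M$, $F$, $h$ be as in Theorem~\ref{T:main}. After subtracting a constant from $h$, we may assume that $|\nabla h|\ge c$ on $\{h\ge-2\}$. Thus $M_0=\{h\le0\}$.

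\subsection{Two families of closed manifolds}
Fix a smooth function $\varphi:\RR\to[0,\infty)$ which vanishes on $(-\infty,-1]$, has positive derivative on $(-1,\infty)$, and satisfies $\varphi(0)=1$. For $T\ge0$ set
\[
 D_T=\big\{(x,y)\in M\times\RR:\ \varphi(h(x)-T)+y^2=1\big\},\qquad
 Z_T=\{x\in M:\ h(x)=T\}.
\]
Give these hypersurfaces the induced Riemannian metrics. Pull the covering, the bundle $F$ and its metric back from $M$. The manifold $D_T$ is the double of $\{h\le T\}$. Over $\{h<T-1\}$ it coincides with $M\times\{\pm1\}$, together with all these structures.

\begin{Lem}\label{L:geom}
The coverings of $D_T$ and $Z_T$ have bounded geometry, uniformly in $T\ge0$. The volumes of $D_T\cap\{h\ge T-2\}$ and of $Z_T$ are $O(e^{-\beta T})$.
\end{Lem}
\begin{proof}
Let $u=\varphi(h-T)+y^2$. In a neighborhood of $D_T$ of fixed size, all derivatives of $u$ are bounded uniformly in $T$. Also $|\nabla u|$ is uniformly bounded below on $D_T$. Indeed, this is clear where $|y|\ge1/2$. Where $|y|\le1/2$ we have $3/4\le\varphi(h-T)\le1$, so both $\varphi'(h-T)$ and $|\nabla h|$ are bounded below. By the implicit function theorem, in normal coordinate balls of $\widetilde M\times\RR$ of a fixed radius, $\widetilde D_T$ is a graph with uniformly bounded derivatives. This proves the first claim for $D_T$.

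For a small fixed $\sigma>0$, the flow of $\nabla u/|\nabla u|^2$ embeds $D_T\times(-\sigma,\sigma)$ into $M\times\RR$ with Jacobian bounded below. It sends the part where $h\ge T-2$ into $\{h\ge T-3\}\times[-2,2]$. The volume bound now follows from Definition~\ref{D:tame}(c). For $Z_T$, repeat the argument with $h$ in place of $u$.
\end{proof}

\begin{Lem}\label{L:flow}
There is $C$ with the following property. For all $T\ge0$ there is a diffeomorphism $D_0\to D_T$, lifting to the coverings and to the flat bundles, which induces an isomorphism $\Phi$ of the $L^2$ de Rham complexes with $\|\Phi^{\pm1}\|\le e^{CT}$. The same holds for $Z_0$ and $Z_T$.
\end{Lem}
\begin{proof}
Choose a smooth $\eta:\RR\to[0,1]$ which equals $0$ on $(-\infty,-2]$ and $1$ on $[-1,\infty)$. Let $\phi_T$ be the flow of $\xi=\eta(h)\nabla h/|\nabla h|^2$. If $h(x)\ge-1$, then $h(\phi_Tx)=h(x)+T$. If $h(x)<-1$, then $h(\phi_Tx)<T-1$. In both cases $\varphi(h(\phi_Tx)-T)=\varphi(h(x))$. So $\phi_T\times\mathrm{id}$ maps $D_0$ onto $D_T$, and $\phi_T$ maps $Z_0$ onto $Z_T$.

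The flow lifts to $\widetilde M$, and it lifts to $F$ by parallel transport. The tensors $\xi$, $\nabla\xi$ and $(g^F)^{-1}\nabla^Fg^F$ are bounded. By Gronwall's inequality, $d\phi_T$, the parallel transport, and their inverses have norm at most $e^{C'T}$. The pull-back of forms is the required isomorphism.
\end{proof}

By Theorem~\ref{T:closed}, the analytic torsions of $D_T$ and $Z_T$ are independent of $T$ whenever they are defined. It remains to find their limits as $T\to\infty$.

\section{The comparison theorem}

\subsection{}
In this section $(Y_T,Y_\infty)$ stands for either $(D_T,\,M\times\{\pm1\})$ or $(Z_T,\,\emptyset)$. Fix a degree $p$. For $0\le T\le\infty$, let $\Delta_T$ be the Laplacian on $p$-forms on $\widetilde Y_T$, and let $N_T$ be its counting function. For the empty manifold all traces are zero. Set
\[
 \Theta_T(\tau)\ =\ \tau\,\Tr(\Delta_T^k+\tau)^{-1},\qquad\tau>0 .
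\]
This function increases with $\tau$. By \eqref{E:HS} and Lemma~\ref{L:geom}, $\Theta_T(1)$ is bounded uniformly in $T$. The spectral theorem gives
\begin{equation}\label{E:log}
 \int_0^1\Theta_T(\tau)\,\frac{d\tau}\tau\ =\ \Tr\log(1+\Delta_T^{-k})\ \in\ [0,\infty].
\end{equation}
So this integral is finite if and only if $\int_0^1N_T(\lambda)\,d\lambda/\lambda$ is finite.

\begin{Thm}\label{T:compare}
1. There are $a,C>0$ such that $\Theta_0(\tau)\le\Theta_\infty(\tau^a)+C\tau^a$ for $0<\tau\le1$.

2. If the integral \eqref{E:log} is finite for $T=\infty$, then it is finite for all $T$, and
\[
 \lim_{T\to\infty}\log\det\Delta_T\ =\ \log\det\Delta_\infty .
\]
\end{Thm}

We prove this by treating the two terms of \eqref{E:split0} separately.

\subsection{The decomposition of the determinant}
For $\lambda>0$ set
\[
 \psi(\lambda)\ =\ \log(1+\lambda^{-k})-k\int_1^\infty e^{-t\lambda}\,\frac{dt}t .
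\]
The logarithmic singularities cancel, so $\psi$ extends continuously to $\lambda=0$. Also $\lambda^k\psi(\lambda)\to1$ as $\lambda\to\infty$. Hence
\[
 L(\Delta_T)\ :=\ -k\,S(\Delta_T)+\Tr\psi(\Delta_T)
\]
is defined with no assumption on the spectrum near zero. It plays the role of the regularized $\log\det(\Delta_T^k+1)$ of \cite{Br}. If \eqref{E:log} is finite, the definitions give
\begin{equation}\label{E:split}
 k\log\det\Delta_T\ =\ L(\Delta_T)-\int_0^1\Theta_T(\tau)\,\frac{d\tau}\tau .
\end{equation}

From now on we write $\eps=\eps(T)=e^{-\beta T/4}$. All constants are independent of $T$ and $\tau$.

\begin{Prop}\label{P:res}
For $T\ge0$ and $0<\tau\le1$,
\[
 |\Theta_T(\tau)-\Theta_\infty(\tau)|\ \le\ C\eps^2/\tau .
\]
\end{Prop}
\begin{proof}
Set $A=\Delta_T^k$, $A'=\Delta_\infty^k$, $R=(A+\tau)^{-1}$ and $R'=(A'+\tau)^{-1}$. Let $W\subset Y_T$ and $W'\subset Y_\infty$ be the sets where $h\ge T-2$. Both have volume $O(\eps^4)$, and the total volumes of $Y_T$ and $Y_\infty$ are bounded. We have $\|(A+1)R\|\le1/\tau$. Hence \eqref{E:HS} gives
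\begin{equation}\label{E:W}
 \begin{aligned}
 \Tr(\one_WR\one_W)&\le\tau^{-1}\big\|(A+1)^{-1/2}\one_W\big\|_2^2\le C\eps^4/\tau,\\
 \|R\one_W\|_1&\le\tau^{-1}\big\|(A+1)^{-1/2}\big\|_2\,\big\|(A+1)^{-1/2}\one_W\big\|_2\le C\eps^2/\tau .
 \end{aligned}
\end{equation}
The same bounds hold for $R'$ and $W'$. If $Y_T=Z_T$, then $W=Y_T$, and the first bound proves the proposition.

Suppose $Y_T=D_T$. Fix a smooth $\chi_0:\RR\to[0,1]$ which equals $1$ on $(-\infty,-2]$ and $0$ on $[-3/2,\infty)$. Set $\chi=\chi_0(h-T)$. Its support lies in the open set where $Y_T$ and $Y_\infty$ coincide. So multiplication by $\chi$ defines an equivariant operator $J$, of norm at most $1$, from forms on $\widetilde Y_\infty$ to forms on $\widetilde Y_T$. Since $0\le1-\chi^2\le\one_W$, the first bound in \eqref{E:W} gives
\begin{equation}\label{E:cut}
 \big|\Tr R-\Tr(J^*RJ)\big|+\big|\Tr R'-\Tr(J^*JR')\big|\ \le\ C\eps^4/\tau .
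\end{equation}

The operator $B=AJ-JA'$ is differential, of order at most $2k-1$. Its coefficients are uniformly bounded and are supported in $W$. Thus $B=\one_WB$, and \eqref{E:ell} gives $\|BR'\|\le C/\tau$. The resolvent identity reads
\[
 RJ-JR'\ =\ -RBR' .
\]
Multiply it by $J^*$ and use the second bound in \eqref{E:W}:
\[
 \big|\Tr(J^*RJ)-\Tr(J^*JR')\big|\ \le\ \|R\one_W\|_1\,\|BR'\|\ \le\ C\eps^2/\tau^2 .
\]
Together with \eqref{E:cut}, this gives $|\Tr R-\Tr R'|\le C\eps^2/\tau^2$, as claimed.
\end{proof}

\begin{Cor}\label{C:local}
$L(\Delta_T)\to L(\Delta_\infty)$ as $T\to\infty$.
\end{Cor}
\begin{proof}
Let $\nu_T$ be the image of the measure $(1+\lambda^k)^{-1}dN_T(\lambda)$ under the map $x=(1+\lambda^k)^{-1}$. The $\nu_T$ are measures on $[0,1]$ of uniformly bounded mass, and
\[
 \Tr(\Delta_T^k+\tau)^{-1}\ =\ \int_0^1\frac{d\nu_T(x)}{1-(1-\tau)x}.
\]
These integrands, for $0<\tau\le1$, span a dense subspace of $C[0,1]$, because their derivatives at $\tau=1$ give all monomials. By Proposition~\ref{P:res}, $\nu_T\to\nu_\infty$ weakly. Hence $\Tr f(\Delta_T)\to\Tr f(\Delta_\infty)$ for every continuous $f$ on $[0,\infty)$ such that $\lambda^kf(\lambda)$ has a finite limit at infinity. This applies to $f=\psi$ and to $f=e^{-t\lambda}$.

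The coefficients $a_j$ in \eqref{E:heat} converge as well. Indeed, they are integrals of uniformly bounded functions which agree outside $W$ and $W'$. So the remainders $r(t)$ converge for every $t$. They are uniformly $O(t^{1/2})$, and dominated convergence in \eqref{E:S} gives $S(\Delta_T)\to S(\Delta_\infty)$.
\end{proof}

Proposition~\ref{P:res} is useless for very small $\tau$. There we use the following estimate.

\begin{Lem}\label{L:theta}
There is $\kappa>0$ such that, for all $0\le T<\infty$ and $\tau>0$,
\[
 \Theta_T(\tau)\le\Theta_0(e^{\kappa T}\tau),\qquad
 \Theta_0(\tau)\le\Theta_T(e^{\kappa T}\tau).
\]
\end{Lem}
\begin{proof}
By Lemmas~\ref{L:flow} and~\ref{L:dil}, $N_T(\lambda)\le N_0(e^{4CT}\lambda)$ and $N_0(\lambda)\le N_T(e^{4CT}\lambda)$. Moreover,
\[
 \Theta_T(\tau)=\int_{[0,\infty)}\frac\tau{\lambda^k+\tau}\,dN_T(\lambda)
 =\int_0^1N_T\Big(\big(\tau(s^{-1}-1)\big)^{1/k}\Big)\,ds .
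\]
So we can take $\kappa=4kC$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:compare}}
Proposition~\ref{P:res} at $\tau=\eps$ gives
\begin{equation}\label{E:eps}
 \Theta_T(\eps)\ \le\ \Theta_\infty(\eps)+C\eps .
\end{equation}
Given $\tau\in(0,1]$, choose $T\ge0$ with $\tau=e^{-\kappa T}\eps$. Then $\eps=\tau^a$ with $a=\beta/(4\kappa+\beta)$. By Lemma~\ref{L:theta}, $\Theta_0(\tau)\le\Theta_T(\eps)$, and part~1 follows from \eqref{E:eps}.

Now suppose that $\int_0^1\Theta_\infty\,d\tau/\tau<\infty$. By part~1 and the substitution $\tau^a\mapsto\tau$, the same holds for $\Theta_0$. By Lemma~\ref{L:theta}, it holds for every $\Theta_T$. In view of \eqref{E:split} and Corollary~\ref{C:local}, we have to show that
\begin{equation}\label{E:goal}
 \int_0^1\Theta_T\,\frac{d\tau}\tau\ \longrightarrow\ \int_0^1\Theta_\infty\,\frac{d\tau}\tau .
\end{equation}
We divide $(0,1]$ at the points $e^{-\kappa T}\eps$ and $\eps$.

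On the upper interval, Proposition~\ref{P:res} gives
\[
 \int_\eps^1|\Theta_T-\Theta_\infty|\,\frac{d\tau}\tau\ \le\ C\eps .
\]
On the lower interval, Lemma~\ref{L:theta} gives
\[
 \int_0^{e^{-\kappa T}\eps}\Theta_T\,\frac{d\tau}\tau\ \le\ \int_0^\eps\Theta_0\,\frac{d\tau}\tau\ \longrightarrow\ 0 .
\]
On the middle interval, monotonicity and \eqref{E:eps} give
\[
 \int_{e^{-\kappa T}\eps}^{\eps}\Theta_T\,\frac{d\tau}\tau\ \le\ \kappa T\,\Theta_T(\eps)\ \le\ \frac{4\kappa}\beta\,|\log\eps|\,\big(\Theta_\infty(\eps)+C\eps\big).
\]
The right hand side tends to zero, since
\[
 |\log\eps|\,\Theta_\infty(\eps)\ \le\ 2\int_\eps^{\sqrt\eps}\Theta_\infty\,\frac{d\tau}\tau\ \longrightarrow\ 0 .
\]
Finally, $\int_0^\eps\Theta_\infty\,d\tau/\tau\to0$. This proves \eqref{E:goal}. \hfill$\square$

\section{Proof of the main theorems}

\subsection{Proof of Theorem~\ref{T:main}}
Take $Y_T=D_T$. Splitting the spectrum at $\lambda=\tau^{1/(2k)}$, we find for $\tau\le1$
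\[
 \Theta_\infty(\tau)\ \le\ N_\infty\big(\tau^{1/(2k)}\big)+2\tau^{1/2}\,\Theta_\infty(1).
\]
Also $N_0(\lambda)\le2\Theta_0(\lambda^k)$. So, by Theorem~\ref{T:compare}, a power bound for $N_\infty$ at zero implies a power bound for $N_0$. Theorem~\ref{T:closed} transfers it to the cellular complex of $D_0$, and Lemma~\ref{L:double} transfers it to $M_0$. This proves part~1.

Under the assumption of part~2, Theorem~\ref{T:compare} applies to both families in every degree. So $D_T$ and $Z_T$ are det-acyclic. By Theorem~\ref{T:closed} and Lemma~\ref{L:flow},
\[
 \rtop(D_0)=\lim_{T\to\infty}\ran(D_T)=2\ran(M),\qquad
 \rtop(Z_0)=\lim_{T\to\infty}\ran(Z_T)=0 .
\]
Lemma~\ref{L:double} now shows that $M_0$ is det-acyclic and that $\rtop(M_0)=\ran(M)$. \hfill$\square$

\subsection{Locally symmetric spaces}\label{SS:symm}
Let $M=\Gamma\backslash X$, $\widetilde M=X$ and $F=\Gamma\backslash(X\times V)$. Let $\fg=\mathfrak k\oplus\fp$ be the Cartan decomposition. Choose a scalar product on $V$ for which $K$ is unitary and $\fp$ is self-adjoint. It defines a $G$-invariant metric on $X\times V$. Thus $(X,F)$ has bounded geometry. The metric on $\det F$ is flat, because $G$ has no non-trivial characters.

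By homogeneity, all the traces in the definition of $\ran(M)$ are proportional to $\vol(M)$. So, when the de Rham complex is det-acyclic,
\begin{equation}\label{E:t}
 \ran(M)\ =\ t(X,V)\vol(M)
\end{equation}
with a constant $t(X,V)$ independent of $\Gamma$. The next lemma is well known, cf.\ \cite{Ol} for trivial $V$.

\begin{Lem}\label{L:planch}
The counting function of the Laplacian on $X$ in degree $p$ is $O(\lambda^{1/2})$ as $\lambda\to0$, unless $\delta(G)=0$ and $p=n/2$.
\end{Lem}
\begin{proof}
We may assume that $V$ is irreducible. By Kuga's lemma \cite[\S II.2]{BW}, $\Delta$ acts on $(L^2(G)\otimes\Lambda^p\fp^*\otimes V)^K$ as a constant minus the Casimir operator. The Plancherel theorem \cite{HC} decomposes this space according to finitely many families $\pi_{P,\sigma,\nu}$, $\nu\in\fa_P^*$. In each family the multiplicity is finite and constant, the Plancherel density is locally bounded, and $\Delta$ acts by $|\nu|^2+c_\sigma$.

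If $\dim\fa_P\ge1$, the set $\{\nu:0\le|\nu|^2+c_\sigma\le\lambda\}$ is bounded and has measure $O(\lambda^{1/2})$. The terms with $\fa_P=0$ are the discrete series, which exist only if $\delta(G)=0$. They contribute finitely many eigenvalues. The eigenvalue zero corresponds to their $(\fg,K)$-cohomology with coefficients in $V$, which is concentrated in degree $n/2$ \cite[\S II.5]{BW}.
\end{proof}

Exhaustion functions without critical points at infinity go back to Raghunathan \cite{Ra} and Harder \cite{Ha}. We need uniform bounds, so we give a direct construction. It uses the observation of Kazhdan and Margulis \cite{KM} that all short vectors can be contracted simultaneously.

\begin{Lem}\label{L:tame}
Some finite covering of $M=\Gamma\backslash X$ carries a tame function.
\end{Lem}
\begin{proof}
We may assume that $G$ is adjoint. A finite covering of $M$ is a Riemannian product of quotients by irreducible lattices \cite{Mo}. The sum of tame functions on the factors is tame on the product. So assume that $\Gamma$ is irreducible.

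If $M$ is compact, take $h=0$. If $X$ has rank one, then $M$ is the union of a compact set and finitely many cusps \cite{GR}. Take for $h$ the height (Busemann) function on each cusp. Its gradient has length one, its derivatives are bounded by homogeneity, and the volumes of its level sets decay exponentially.

In the remaining case, Margulis' arithmeticity theorem allows us to assume that $G=\mathbf G(\RR)^0$ for a semisimple $\QQ$-group $\mathbf G$, and that $\Gamma\subset\mathbf G(\QQ)$ is arithmetic \cite[Ch.~5]{Mo}. Let $\fg_\ZZ\subset\fg_\QQ$ be a $\Gamma$-invariant lattice. Let $\mathbf P$ be a minimal parabolic $\QQ$-subgroup with nilradical $\fn$, and let $\fa$ be the Lie algebra of a maximal $\QQ$-split torus in $\mathbf P$. Choose the base point $x_0\in X$ so that $\fa\subset\fp$. The Cartan involution at $x_0$ defines a Euclidean norm on $\fg$ for which the weight spaces of $\fa$ are orthogonal.

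For $x=gx_0$ put $\|v\|_x=\|\Ad(g^{-1})v\|$. Let $d=\dim\fg$, and set
\[
 \mathcal E(x)=\sum_{0\ne v\in\fg_\ZZ}\|v\|_x^{-d-1},\qquad
 h=\log\mathcal E,\qquad
 \ell(x)=\min_{0\ne v\in\fg_\ZZ}\|v\|_x .
\]
These functions are $\Gamma$-invariant. For $r\ge\ell$ there are at most $(3r/\ell)^d$ lattice vectors of norm at most $r$. Hence
\begin{equation}\label{E:tail}
 \sum_{\|v\|_x\ge r}\|v\|_x^{-d-1}\ \le\ C\ell^{-d}r^{-1},\qquad r\ge\ell .
\end{equation}
In particular, $h=-(d+1)\log\ell+O(1)$. By homogeneity, every left-invariant derivative of $g\mapsto\|\Ad(g^{-1})v\|^{-d-1}$ is bounded by a constant times this function, uniformly in $v$. So $|\nabla^j\mathcal E|\le C_j\mathcal E$, and condition (a) of Definition~\ref{D:tame} follows.

By reduction theory \cite[\S\S12, 15]{Bo}, every point of $M$ has a representative
\[
 x\ =\ q\,w\,e^Hx_0 .
\]
Here $q$ lies in a finite subset of $\mathbf G(\QQ)$, $w$ lies in a compact subset of $\mathbf P(\RR)$, and $H\in\fa$ satisfies $\alpha(H)\ge-C$ for all simple roots $\alpha$. The elements $e^{-H}we^H$ stay in a compact set. The volume of the part with $|H|\ge r$ decays exponentially in $r$.

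For $v\in\fg_\ZZ$, decompose $\Ad(q^{-1})v=\sum_\mu v_\mu$ into weight vectors. Both $q$ and this decomposition are rational, so the $v_\mu$ lie in fixed lattices. Up to uniform multiplicative constants,
\begin{equation}\label{E:siegel}
 \|v\|_x\ \asymp\ \max_\mu\,e^{-\mu(H)}\|v_\mu\| .
\end{equation}
This gives $\ell(x)\ge C^{-1}e^{-C|H|}$. Testing on rational vectors in the simple root spaces gives $\ell(x)\le Ce^{-|H|/C}$. So $h$ lies between two linear functions of $|H|$ with positive slopes. Hence $h$ is proper and bounded below on $M$, and it satisfies (c).

It remains to check (b). If $v\notin\Ad(q)\fn$, then $v_\mu\ne0$ for some weight $\mu$ which is zero or negative. By \eqref{E:siegel}, $\|v\|_x\ge r_0$ for a fixed $r_0>0$. When $\ell(x)\le r_0$, estimate \eqref{E:tail} shows that such vectors contribute only a fraction $O(\ell)$ of $\mathcal E(x)$.

Choose $H_0\in\fa$ with $\mu(H_0)\ge1$ for all positive roots $\mu$. Consider the curve $x(s)=qwe^He^{sH_0}x_0$, which has speed $|H_0|$. If $0\ne v\in\Ad(q)\fn$, then $\Ad(qwe^H)^{-1}v\in\fn$, and therefore $\frac d{ds}\log\|v\|_{x(s)}\le-1$. For all other $v$ this derivative is uniformly bounded. Consequently
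\[
 \frac d{ds}\Big|_{s=0}h(x(s))\ \ge\ d+1-O(\ell(x)).
\]
Since $\ell\to0$ at infinity in $M$, we obtain $|\nabla h|\ge1/|H_0|$ outside a compact set.
\end{proof}

\subsection{Proof of Theorem~\ref{T:lattice}}
Both assertions are unchanged when $\Gamma$ is replaced by a subgroup of finite index. By Lemma~\ref{L:tame} we may therefore assume that $M=\Gamma\backslash X$ has a tame function. Its core $M_0$ is a finite classifying space for $\Gamma$.

Lemma~\ref{L:planch} and part~1 of Theorem~\ref{T:main} give $N_p(\lambda)=O(\lambda^a)$ for the cellular complex of $M_0$, unless $\delta(G)=0$ and $p=n/2$. In that case \eqref{E:hodge} gives
\[
 N_p(\lambda)-N_p(0)\ \le\ N_{p-1}(\lambda)+N_{p+1}(\lambda)\ =\ O(\lambda^a).
\]
This proves part~1. If $\delta(G)>0$, the de Rham complex is det-acyclic by Lemma~\ref{L:planch}. Part~2 of Theorem~\ref{T:main} and \eqref{E:t} then give $\rtop(\Gamma,V)=t(X,V)\vol(\Gamma\backslash X)$. \hfill$\square$

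\begin{thebibliography}{99}

\bibitem{ABFG} M.~Abert, N.~Bergeron, M.~Fr\k{a}czyk, and D.~Gaboriau, \emph{On homology torsion growth}, J. Eur. Math. Soc. \textbf{27} (2025).

\bibitem{Be} T.~Berland, \emph{Asymptotic behaviour of analytic torsion and cohomological torsion for $\QQ$-rank $1$ arithmetic groups}, arXiv:2604.22711.

\bibitem{Bo} A.~Borel, \emph{Introduction aux groupes arithm\'etiques}, Hermann, 1969.

\bibitem{BW} A.~Borel and N.~Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

\bibitem{Br} M.~Braverman, \emph{New proof of the Cheeger--M\"uller theorem}, Ann. Global Anal. Geom. \textbf{23} (2003), 77--92.

\bibitem{BFKM} D.~Burghelea, L.~Friedlander, T.~Kappeler, and P.~McDonald, \emph{Analytic and Reidemeister torsion for representations in finite type Hilbert modules}, Geom. Funct. Anal. \textbf{6} (1996), 751--859.

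\bibitem{CFM} A.~Carey, M.~Farber, and V.~Mathai, \emph{Determinant lines, von Neumann algebras and $L^2$ torsion}, J. Reine Angew. Math. \textbf{484} (1997), 153--181.

\bibitem{CG} J.~Cheeger and M.~Gromov, \emph{Bounds on the von Neumann dimension of $L^2$-cohomology and the Gauss--Bonnet theorem for open manifolds}, J. Differential Geom. \textbf{21} (1985), 1--34.

\bibitem{CGT} J.~Cheeger, M.~Gromov, and M.~Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. \textbf{17} (1982), 15--53.

\bibitem{Ef} A.~V.~Efremov, \emph{Cell decompositions and the Novikov--Shubin invariants}, Russian Math. Surveys \textbf{46} (1991), 219--220.

\bibitem{GR} H.~Garland and M.~S.~Raghunathan, \emph{Fundamental domains for lattices in ($\RR$-)rank $1$ semisimple Lie groups}, Ann. of Math. \textbf{92} (1970), 279--326.

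\bibitem{Gr} \L.~Grabowski, \emph{Group ring elements with large spectral density}, Math. Ann. \textbf{363} (2015), 637--656.

\bibitem{GS} M.~Gromov and M.~Shubin, \emph{Von Neumann spectra near zero}, Geom. Funct. Anal. \textbf{1} (1991), 375--404.

\bibitem{Ha} G.~Harder, \emph{A Gauss--Bonnet formula for discrete arithmetically defined groups}, Ann. Sci. \'Ecole Norm. Sup. \textbf{4} (1971), 409--455.

\bibitem{HC} Harish-Chandra, \emph{Harmonic analysis on real reductive groups III}, Ann. of Math. \textbf{104} (1976), 117--201.

\bibitem{Ka} H.~Kammeyer, \emph{$L^2$-invariants of nonuniform lattices in semisimple Lie groups}, Algebr. Geom. Topol. \textbf{14} (2014), 2475--2509.

\bibitem{KLR} H.~Kammeyer, W.~L\"uck, and H.~R\"uping, \emph{The Farrell--Jones conjecture for arbitrary lattices in virtually connected Lie groups}, Geom. Topol. \textbf{20} (2016), 1275--1287.

\bibitem{KM} D.~Kazhdan and G.~Margulis, \emph{A proof of Selberg's hypothesis}, Mat. Sbornik \textbf{75} (1968), 163--168.

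\bibitem{Lo} J.~Lott, \emph{Heat kernels on covering spaces and topological invariants}, J. Differential Geom. \textbf{35} (1992), 471--510.

\bibitem{LL} J.~Lott and W.~L\"uck, \emph{$L^2$-topological invariants of $3$-manifolds}, Invent. Math. \textbf{120} (1995), 15--60.

\bibitem{Lu} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem{LSW} W.~L\"uck, R.~Sauer, and C.~Wegner, \emph{$L^2$-torsion, the measure-theoretic determinant conjecture, and uniform measure equivalence}, J. Topol. Anal. \textbf{2} (2010), 145--171.

\bibitem{LS} W.~L\"uck and T.~Schick, \emph{$L^2$-torsion of hyperbolic manifolds of finite volume}, Geom. Funct. Anal. \textbf{9} (1999), 518--567.

\bibitem{Ma} V.~Mathai, \emph{$L^2$-analytic torsion}, J. Funct. Anal. \textbf{107} (1992), 369--386.

\bibitem{MM} J.~Matz and W.~M\"uller, \emph{Analytic torsion for arithmetic locally symmetric manifolds and approximation of $L^2$-torsion}, J. Funct. Anal. \textbf{284} (2023).

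\bibitem{Mo} D.~W.~Morris, \emph{Introduction to arithmetic groups}, Deductive Press, 2015.

\bibitem{Ol} M.~Olbrich, \emph{$L^2$-invariants of locally symmetric spaces}, Doc. Math. \textbf{7} (2002), 219--237.

\bibitem{Ra} M.~S.~Raghunathan, \emph{A note on quotients of real algebraic groups by arithmetic subgroups}, Invent. Math. \textbf{4} (1968), 318--335.

\bibitem{Roe} J.~Roe, \emph{An index theorem on open manifolds I}, J. Differential Geom. \textbf{27} (1988), 87--113.

\bibitem{Sh1} M.~Shubin, \emph{Spectral theory of elliptic operators on non-compact manifolds}, Ast\'erisque \textbf{207} (1992), 35--108.

\bibitem{Sh2} M.~Shubin, \emph{De Rham theorem for extended $L^2$-cohomology}, Amer. Math. Soc. Transl. Ser.~2 \textbf{184} (1998), 217--231.

\bibitem{Wa} B.~Wa{\ss}ermann, \emph{The $L^2$-torsion for representations of hyperbolic lattices}, preprint, 2020.

\bibitem{Zh} W.~Zhang, \emph{An extended Cheeger--M\"uller theorem for covering spaces}, Topology \textbf{44} (2005), 1093--1131.

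\end{thebibliography}
\end{document}
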